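# The Bochner spectrum of Jacobi fields and new manifolds of nonnegative curvature

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $P_0,\dots,P_m$ be real symmetric matrices of order $N=2l$ with $P_iP_j+P_jP_i=2\delta_{ij}I$, where $m\ge1$ and $l\ge m+2$. Set
$$M=\{x\in\mathbb R^N:\ |x|=1,\ \langle P_jx,x\rangle=0\ \text{ for } 0\le j\le m\}.$$
By the work of Ferus, Karcher and Münzner [FKM], $M$ is a bundle of $(l-m-1)$-spheres over $S^{l-1}$, and the tubes about $M$ in $S^{N-1}$ are isoparametric hypersurfaces. For $m=1,2$, and for suitable systems with $m=4$, $M$ is a classical Stiefel manifold. In general it is inhomogeneous, and the induced metric has curvatures of both signs. Does $M$ always carry a metric of nonnegative sectional curvature? Qian, Tang and Yan determined when the induced metric has this property [QTY-II], and they constructed such a metric for $m=3$ [QTY-I]. As far as we know, the general case has remained open. The known closed manifolds of nonnegative curvature come from quotients of compact Lie groups and from gluing two disc bundles, as in [C], [GZ] and [GKS]. Neither construction is visibly available for $M$.

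There is a stronger condition. A real analytic Riemannian manifold $Y$ has an *entire Grauert tube* if $TY$ has a complex structure for which $t+iy\mapsto y\dot\gamma(t)$ is holomorphic on $\mathbb C$ for every geodesic $\gamma$ ([GS], [LS], [Sz]). Lempert and Szőke showed that the curvature is then nonnegative. Aguilar [Ag] showed that free isometric quotients of products of compact groups and Euclidean spaces have entire tubes. As recorded in [To-I] and [Ch], all known examples are of this kind, which leaves the problem of whether there are any others.

We settle both problems. Give $M$ the metric whose dual norm is
$$|p|^2+\sum_{j<k}\langle P_jP_kx,p\rangle^2,\qquad p\in T_xM\subset\mathbb R^N .$$
*For every Clifford system this metric has an entire Grauert tube and nonnegative sectional curvature* (Theorem 6.2). Moreover, *infinitely many of the manifolds $M$ are not homotopy equivalent to any biquotient* (Theorem 7.4). It follows that every closed isoparametric hypersurface of a sphere, and every focal manifold, admits nonnegative curvature. We also obtain complete metrics of nonnegative curvature on the corresponding vector bundles over spheres.

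The method resembles that of Krötz, Kunze and Stanton [KKS]. They read the holomorphic extension of a matrix coefficient from its Bochner measure, that is, from its Fourier transform along an abelian subgroup. To compute this measure they pass to a realization adapted to the subgroup. We do something similar for the matrix coefficients of a linearized geodesic flow. Nonnegative curvature follows once a certain spectrum lies in a half-line, and an adapted realization shows where the spectrum lies.

In §1 and §2 we turn this into a criterion, and show that the criterion is stable under sums of commuting Hamiltonians. In §3 we construct a Hamiltonian from the Casimir element of $\mathfrak{so}(m+2,2)$. Its spectrum is located in §4 for special initial vectors and in §5 for all of them. The metric on $M$ is treated in §6, and §7 contains three applications.

## §1. Laplace transforms and Lagrangian curves

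Let $T$ be a bounded continuous function on $\mathbb R$ with values in a finite dimensional complex normed space. Write $T(t)=\int e^{it\nu}\,d\sigma(\nu)$ in the sense of distributions. We call the support of $\sigma$ the *Bochner spectrum* of $T$.

Let $\mathbb H$ be the closed upper half-plane. A map on $\mathbb H$ will be called holomorphic if it is continuous, and holomorphic in the interior. Such a map is determined by its values on $\mathbb R$. We use the following classical facts about $H^\infty$ (see [Ga, Ch. I, II]).

**Proposition 1.1.** *The following are equivalent:*

(i) *the Bochner spectrum of $T$ lies in $[0,\infty)$;*

(ii) *$T$ has a bounded holomorphic extension to $\mathbb H$;*

(iii) *the Poisson integral of $T$ is holomorphic.*

*The extension in* (ii) *is the Poisson integral, so its norm is at most $\sup_{\mathbb R}\|T\|$.*

Let $(V,\omega)$ be a real symplectic space of dimension $2n$. On $V_{\mathbb C}$ consider the Hermitian form
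$$q(v,v')=i\,\omega(v,\overline{v'}),\qquad q(v)=q(v,v).$$
A *polarization* is a decomposition $V_{\mathbb C}=V_+\oplus V_-$ in which $V_+$ is Lagrangian, $q>0$ on $V_+$, and $V_-=\overline{V_+}$. We norm $V_\pm$ by $\pm q$, so that $q(v)=|v_+|^2-|v_-|^2$.

The $n$-dimensional subspaces on which $q\geq0$ are exactly the graphs of the contractions $T:V_+\to V_-$. The graph of a linear map $T$ is Lagrangian if and only if the bilinear form $\omega(u,Tu')$ on $V_+$ is symmetric. The complexification of a real Lagrangian is the graph of an isometry.

A continuous curve $L(t)$ of real Lagrangians will be called *positive* if $L(t)_{\mathbb C}$ extends to a holomorphic family of $n$-dimensional subspaces $L(z)$, $z\in\mathbb H$, with $q\ge0$ on $L(z)$. This notion is invariant under real symplectic isomorphisms.

**Lemma 1.2.** *Fix any polarization, and let $L(t)_{\mathbb C}$ be the graph of $T(t)$. Then $L$ is positive if and only if the Bochner spectrum of $T$ lies in $[0,\infty)$.*

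*Proof.* Positivity means that $T$ extends to a holomorphic family of contractions. Since $\|T(t)\|=1$, Proposition 1.1 applies. ∎

**Lemma 1.3.** *Let $L(s,t)$ be a continuous family of real Lagrangians which is positive in each variable when the other is fixed. Then $t\mapsto L(t,t)$ is positive.*

*Proof.* Let $T(z_1,z_2)$ be the Poisson integral of $T(s,t)$ in both variables. It is a continuous family of contractions on $\mathbb H^2$. The two integrations can be done in either order, so it is holomorphic in each variable. Hence $T(z,z)$ is holomorphic. ∎

## §2. Positive Hamiltonians

Let $Y$ be a manifold. On $T^*Y$ we use $\omega=\sum dx_j\wedge dp_j$, and we define Hamiltonian fields by $\omega(X_H,\cdot)=dH$. Suppose that $H$ has a complete flow $\phi_t$. For $w\in T^*Y$ put
$$L_w(t)=\{v\in T_w(T^*Y):\ d\phi_t(v)\text{ is vertical}\}.$$
We call $H$ *positive* if all the curves $L_w$ are positive.

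The next result is essentially due to Lempert and Szőke [LS]. See [HK] for the description of Grauert tubes by the flow in imaginary time.

**Proposition 2.1.** *Let $Y$ be a complete Riemannian manifold for which $H=\frac12|p|^2$ is positive. Then*

(i) *$q$ is positive definite on $L_w(z)$ for $\operatorname{Im}z>0$;*

(ii) *$Y$ has nonnegative sectional curvature.*

*Proof.* Identify $T_w(T^*Y)$ with the space of Jacobi fields $\xi$ along the geodesic $\gamma$ determined by $w$. Then $L_w(t)=\{\xi:\xi(t)=0\}$.

(i) Suppose that $v=u+T(z_0)u$ satisfies $q(v)=0$, where $\operatorname{Im}z_0>0$. Then $|T(z)u|$ has an interior maximum, so $T(z)u$ is constant. Thus $v\in L_w(t)_{\mathbb C}$ for all $t$, and the Jacobi field $v$ is zero.

(ii) Use the coordinates $(\xi(0),\xi'(0))$. The form $q$ vanishes on $\{\xi'(0)=0\}$. By (i) we can therefore write
$$L_w(z)=\{(-f(z)e,e):e\in T_{\gamma(0)}Y\otimes\mathbb C\}$$
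for $\operatorname{Im}z>0$, and also for real $z$ near $0$. For real $e$ we have $q(-f(z)e,e)=2\operatorname{Im}\langle f(z)e,e\rangle$.

Thus $F(z)=\langle f(z)e,e\rangle$ has nonnegative imaginary part and is real on an interval about $0$. The positive measure $\sigma$ in its Nevanlinna representation vanishes on that interval, and
$$F'''(0)=6\int s^{-4}\,d\sigma(s)\ge0 .$$
Let $R$ be the Jacobi operator of $\gamma$ at $t=0$. In a parallel frame the two fundamental solutions of the Jacobi equation are $I-\frac12Rt^2+O(t^3)$ and $tI-\frac16Rt^3+O(t^4)$. So $f(t)=tI+\frac13Rt^3+O(t^4)$, and $\langle Re,e\rangle\ge0$. ∎

**Proposition 2.2.** *If $H_1$ and $H_2$ are positive and $\{H_1,H_2\}=0$, then $H_1+H_2$ is positive.*

*Proof.* The flows $\phi^1,\phi^2$ commute, and the sum has the complete flow $\phi^1_t\phi^2_t$. Let $L(s,t)$ be the inverse image of the vertical space under $d(\phi^1_s\phi^2_t)_w$. For fixed $t$ it is the image, under a real symplectic isomorphism, of the curve of $H_1$ at $\phi_t^2(w)$. So it is positive in $s$, and likewise in $t$. Apply Lemma 1.3. ∎

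## §3. The invariant Hamiltonian

From now on $V=\mathbb R^N\times\mathbb R^N=T^*\mathbb R^N$, with points $w=(x,p)$ and vertical space $\Lambda=\{x=0\}$. Set
$$\mathcal S=\operatorname{span}(I,P_0,\dots,P_m),\qquad \mathfrak l=\mathcal S\oplus\operatorname{span}(P_jP_k:j<k),$$
$$\mathfrak g=\left\{\begin{pmatrix}A&B\\-S&-A^{t}\end{pmatrix}:\ A\in\mathfrak l,\ B,S\in\mathcal S\right\}\subset\mathfrak{sp}(V).$$
Let $\mathfrak n\subset\mathfrak g$ be given by $A=B=0$. Note that $\mathfrak nV\subset\Lambda$.

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, where $\mathfrak k$ consists of the skew matrices and $\mathfrak p$ of the symmetric ones. The element $\mathbf j=\begin{pmatrix}0&I\\-I&0\end{pmatrix}$ of $\mathfrak k$ commutes with $\mathfrak k$ and anticommutes with $\mathfrak p$. Its eigenspaces
$$W_\pm=\{(\mp ie,e):e\in\mathbb C^N\}$$
form a polarization. We have $\mathfrak p_{\mathbb C}=\mathfrak p_+\oplus\mathfrak p_-$, where the elements of $\mathfrak p_\pm$ map $V_{\mathbb C}$ into $W_\pm$ and annihilate $W_\pm$. The two summands are complex conjugate, and each has dimension $m+2$.

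**Lemma 3.1.** (i) *$\mathfrak g$ is a semisimple Lie algebra.*

(ii) *$\Lambda_{\mathbb C}$ is the graph over $W_+$ of an element $T_0\in\mathfrak p_-$.*

(iii) *The projection $\mathfrak n_{\mathbb C}\to\mathfrak p_+$ along $\mathfrak k_{\mathbb C}+\mathfrak p_-$ is bijective.*

*Proof.* (i) The Clifford relations give $[\mathfrak l,\mathfrak l]\subset\mathfrak l$, $BS\in\mathfrak l$ and $AB+BA^t\in\mathcal S$. So $\mathfrak g$ is a Lie algebra. It is stable under transposition, hence reductive. A central element commutes with $\operatorname{diag}(I,-I)$, so it has $B=S=0$. It also satisfies $AB'+B'A^t=0$ for all $B'\in\mathcal S$. Then $A$ is skew and commutes with every $P_j$, which forces $A=0$.

(ii) Take $T_0=\frac12\begin{pmatrix}-I&iI\\ iI&I\end{pmatrix}$. It sends $(-ie,e)$ to $(ie,e)$.

(iii) The $\mathfrak p_+$-component of an element of $\mathfrak g_{\mathbb C}$ is its block $W_-\to W_+$. For the element of $\mathfrak n_{\mathbb C}$ given by $S$, this block is $(ie,e)\mapsto-\frac i2(-iSe,Se)$. So the projection is injective, and the dimensions agree. ∎

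Let $G\subset Sp(V)$ be the connected group with Lie algebra $\mathfrak g$. Being linear and semisimple, it is closed. Let $K$ be the compact subgroup with Lie algebra $\mathfrak k$. The invariant form
$$\beta(a,b)=-\tfrac1{2N}\operatorname{tr}(ab)$$
is positive definite on $\mathfrak k$ and negative definite on $\mathfrak p$. Define the equivariant moment map $\mu:V\to\mathfrak g$ by
$$\beta(\mu(w),a)=\tfrac12\,\omega(aw,w)=\langle Ax,p\rangle+\tfrac12\langle Bp,p\rangle+\tfrac12\langle Sx,x\rangle .$$
Differentiation and equivariance give
$$\omega(aw,v)=\beta(a,d\mu_w(v)),\qquad \omega(aw,bw)=\beta([\mu(w),a],b).\tag{3.1}$$

Our Hamiltonian is $H=\frac12\beta(\mu,\mu)$. The matrices $I,P_j,P_jP_k$ are orthonormal for $\frac1N\operatorname{tr}(A^tA')$, and therefore
$$\begin{aligned}2H={}&|x|^2|p|^2-\langle x,p\rangle^2+\sum_j\Big(\langle P_jx,x\rangle\langle P_jp,p\rangle-\langle P_jx,p\rangle^2\Big)\\&+\sum_{j<k}\langle P_jP_kx,p\rangle^2 .\end{aligned}\tag{3.2}$$

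**Proposition 3.2.** *$H$ is $G$-invariant. Its flow is $\phi_t(w)=e^{t\mu(w)}w$, and $\mu$ is constant along the flow.*

*Proof.* Invariance is clear. By (3.1), $X_H(w)=\mu(w)w$. Equivariance gives $\mu(e^{t\mu(w)}w)=\mu(w)$, so the stated curve is an integral curve. ∎

The formula for $\phi_z$ makes sense for all complex $z$. The differential $(d\phi_z)_w$ is a symplectic automorphism of $V_{\mathbb C}$, and it is entire in $z$. We put
$$L_w(z)=(d\phi_z)_w^{-1}\Lambda_{\mathbb C}.$$

*Remark.* The algebra $\mathfrak g\cong\mathfrak{so}(m+2,2)$ is the conformal algebra of the Jordan algebra $\mathcal S$, and $M$ is the Stiefel manifold of its representation in the sense of [FK, Ch. XVI]. For $m=1$, the duality of [Ho] identifies $H$ with the Casimir function of $O(l)$. For general $m$ the group $O(l)$ is lost, but $\mathfrak g$ and $H$ survive.

## §4. The Bochner spectrum: balanced vectors

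Call $w\in V$ *balanced* if $\mu(w)\in\mathfrak k$ and $aw\ne0$ for all nonzero $a\in\mathfrak p$. In this section we fix a balanced $w$ and write $\mu=\mu(w)$.

The operator $\operatorname{ad}\mu$ preserves $\mathfrak k_{\mathbb C}$, $\mathfrak p_+$ and $\mathfrak p_-$. It is diagonalizable with imaginary eigenvalues. We say that $a$ has *frequency* $\nu$ if $[\mu,a]=i\nu a$. For such an $a$ and any $b\in\mathfrak g_{\mathbb C}$, (3.1) gives
$$q(aw,bw)=-\nu\,\beta(a,\bar b).\tag{4.1}$$

**Lemma 4.1.** *The frequencies on $\mathfrak p_+$ are positive, and those on $\mathfrak p_-$ are negative. For $z\in\mathbb H$, the form $q$ is nonnegative on $\Lambda(z)=e^{-z\mu}\Lambda_{\mathbb C}$.*

*Proof.* Let $0\neq a\in\mathfrak p_+$ have frequency $\nu$. Since $w$ is real and balanced, $aw$ is a nonzero vector of $W_+$. So $q(aw)>0$, while $\beta(a,\bar a)<0$. By (4.1), $\nu>0$. Conjugation gives the statement for $\mathfrak p_-$.

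Since $\mu$ preserves $W_\pm$, the space $\Lambda(z)$ is the graph of $e^{-z\operatorname{ad}\mu}T_0$. As $T_0\in\mathfrak p_-$, this is a trigonometric polynomial with Bochner spectrum in $(0,\infty)$. Apply Lemma 1.2. ∎

We now describe the realization of $V$ adapted to the flow. Let
$$\mathfrak g_0=\ker\operatorname{ad}\mu,\qquad \mathfrak g_1=[\mu,\mathfrak g].$$
By Lemma 4.1, $\mathfrak g_0\subset\mathfrak k$ and $\mathfrak p\subset\mathfrak g_1$. By (3.1), $a\mapsto aw$ maps $\mathfrak g_1$ isomorphically onto a symplectic subspace $V_1$. Its symplectic complement is
$$V_0=\{v:\ d\mu_w(v)\in\mathfrak g_0\},$$
and $d\mu_w$ vanishes on $\mathfrak g_0w\subset V_0$. Define linear maps $U_z$ and $\Theta$ by
$$\begin{aligned}U_z(aw)&=(e^{z\operatorname{ad}\mu}a)w,&\Theta(aw)&=0&&(a\in\mathfrak g_1),\\ U_zv&=v,&\Theta v&=d\mu_w(v)\,w&&(v\in V_0).\end{aligned}$$
The formula for $U_z(aw)$ then holds for all $a\in\mathfrak g_{\mathbb C}$. The maps $U_z$ are symplectic, and $\Theta^2=0$.

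**Lemma 4.2.** *We have $L_w(z)=(1-z\Theta)\,U_z\Lambda(z)$. Moreover, $q((1-z\Theta)v)\ge q(v)$ for $z\in\mathbb H$ and $v\in V_{\mathbb C}$.*

*Proof.* The flow commutes with $G$, so
$$d\phi_z(aw)=ae^{z\mu}w=e^{z\mu}U_{-z}(aw).$$
If $v\in V_0$, then $d\mu_w(v)$ commutes with $\mu$, so $d\phi_z(v)=e^{z\mu}(v+z\Theta v)$. Hence $d\phi_z=e^{z\mu}U_{-z}(1+z\Theta)$, which gives the first assertion.

Let $v_0$ be the component of $v$ in $(V_0)_{\mathbb C}$, and put $b=d\mu_w(v_0)\in\mathfrak k_{\mathbb C}$. By (3.1), $\omega(\Theta v,\bar v)=\beta(b,\bar b)\ge0$ and $\omega(\Theta v,\Theta\bar v)=0$. Therefore
$$q((1-z\Theta)v)=q(v)+2(\operatorname{Im}z)\,\beta(b,\bar b).\qquad∎$$

**Theorem 4.3.** *If $w$ is balanced, then $q\ge0$ on $L_w(z)$ for all $z\in\mathbb H$.*

*Proof.* By Lemma 4.2 it suffices to treat $U_z\Lambda(z)$. We choose a polarization in which $U_z$ acts by characters. Let $\mathfrak k_-\subset\mathfrak k_{\mathbb C}$ be spanned by the elements of negative frequency, and let $V_{0,\pm}$ be any polarization of $V_0$. Put
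$$V_+'=\mathfrak k_-w\oplus V_{0,+},\qquad V_+=\mathfrak p_+w\oplus V_+',\qquad V_-=\overline{V_+}.$$
By (3.1), (4.1) and Lemma 4.1 this is a polarization of $V$, and $U_z$ preserves it.

By Lemma 4.1, $\Lambda(z)$ is the graph of a holomorphic family of contractions $T(z):V_+\to V_-$, $z\in\mathbb H$. So $U_z\Lambda(z)$ is the graph of $\widetilde T(z)=U_zT(z)U_{-z}$. It is Lagrangian, so the form
$$\tau_z(u,u')=\omega(u,\widetilde T(z)u')=\omega(U_{-z}u,\,T(z)U_{-z}u')$$
on $V_+$ is symmetric. We locate the Bochner spectrum of its coefficients.

First let $u,u'\in V_+'$ be eigenvectors of $U$, with frequencies $\nu,\nu'\le0$. Then
$$\tau_z(u,u')=e^{-iz(\nu+\nu')}\,\omega(u,T(z)u').$$
The spectrum has been translated to the right, and this function is bounded on $\mathbb H$.

Next let $a\in\mathfrak n_{\mathbb C}$. Since $aV_{\mathbb C}\subset\Lambda_{\mathbb C}$,
$$U_{-z}(aw)=e^{-z\mu}ae^{z\mu}w\in\Lambda(z).$$
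So the fixed vector $aw$ lies in $U_z\Lambda(z)$ for all $z$. In other words, $\widetilde T(z)(aw)_+=(aw)_-$. Hence $\tau_z(u,(aw)_+)$ is constant in $z$ for every $u\in V_+$.

Modulo $V_+'$, the vector $(aw)_+$ equals $a_+w$, where $a_+$ is the $\mathfrak p_+$-component of $a$. By Lemma 3.1(iii),
$$V_+=(\mathfrak n_{\mathbb C}w)_+\oplus V_+'.$$
Since $\tau_z$ is symmetric, the two cases account for all its coefficients. Thus $\widetilde T$ is bounded on $\mathbb H$. For real $t$ it is an isometry, because $U_t\Lambda(t)$ is the complexification of a real Lagrangian. By Proposition 1.1, $\widetilde T(z)$ is a contraction for all $z\in\mathbb H$. ∎

*Remark.* On $\mathfrak p_+w$ the group $U$ translates the spectrum to the left, because $\beta$ is negative on $\mathfrak p$. The proof succeeds because there are exactly as many constant vectors $aw$, $a\in\mathfrak n$, as there are such directions.

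## §5. General vectors

We remove the hypothesis on $w$ by enlarging the Clifford module and using minimal vectors, as in Kempf and Ness [KN].

**Theorem 5.1.** *For every $w\in V$ and $z\in\mathbb H$, the form $q$ is nonnegative on $L_w(z)$. In particular, $H$ is positive.*

*Proof.* Consider the Clifford system $P_j\otimes I$ on $\mathbb R^N\otimes\mathbb R^{2N}$. Its phase space $V'=V\otimes\mathbb R^{2N}$ is the space of square matrices of order $2N$, and $G$ acts on it by left multiplication. Identify $V$ with the matrices supported in the first column. The moment map and the flow of $V'$ restrict to those of $V$, so $L_w(z)\subset L'_w(z)$. It therefore suffices to treat $V'$.

The space $L'_w(z)$ depends continuously on $w$, so we may assume that $w\in V'$ is invertible. Since $G$ is closed in $SL(V)$, the function $g\mapsto|gw|^2$ is then proper. It attains its minimum at some $g$.

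Let $G_\Lambda$ be the stabilizer of the vertical space. Its Lie algebra is given by $B=0$, and together with $\mathfrak k$ it spans $\mathfrak g$. The $K$-orbit of the base point of $G/G_\Lambda$ is thus open and compact, so $G=KG_\Lambda$. As $K$ preserves the norm, we may take $g\in G_\Lambda$. Then $L'_{gw}(z)=gL'_w(z)$, and we may replace $w$ by $gw$.

Now $\langle aw,w\rangle=0$ for all $a\in\mathfrak p$. Since $\mathbf j\mathfrak p=\mathfrak p$ and $\omega(aw,w)=-\langle\mathbf jaw,w\rangle$, this says that $\mu(w)\in\mathfrak k$. Also $aw\neq0$ for $a\ne0$, because $w$ is invertible. So $w$ is balanced, and Theorem 4.3 applies. ∎

## §6. The metric on $M$

**Lemma 6.1.** *Let $\mathcal S'\subset\mathcal S$ be a subspace, and let $Y\subset\mathbb R^N$ be a common level set of the functions $\langle Sx,x\rangle$, $S\in\mathcal S'$. Suppose that $S\mapsto Sx$ is injective on $\mathcal S'$ for each $x\in Y$. Then $H$ descends to a positive Hamiltonian $H_Y$ on $T^*Y$.*

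*Proof.* $Y$ is a submanifold with normal space $\mathcal S'x$. Let $Z=Y\times\mathbb R^N$, and let $\pi:Z\to T^*Y$ be restriction of covectors. Then $\pi$ pulls the symplectic form back to $\omega|_Z$.

Invariance under $\exp\mathfrak n$ gives $H(x,p-Sx)=H(x,p)$, so $H|_Z=H_Y\circ\pi$. The flow preserves $\mu$, hence $Z$. Thus $\pi$ carries it to the flow of $H_Y$, which is therefore complete.

For $w\in Z$ and real $t$ we have
$$\ker d\pi\subset L_w(t)\subset T_wZ,$$
and $d\pi(L_w(t))$ is the curve of $H_Y$ at $\pi(w)$. After complexification the two inclusions hold for all $z$, by analytic continuation. So $d\pi(L_w(z))$ is a holomorphic extension of that curve. By Theorem 5.1, $q\geq0$ on it for $z\in\mathbb H$. ∎

**Theorem 6.2.** *The metric on $M$ with dual norm*
$$|p|^2+\sum_{j<k}\langle P_jP_kx,p\rangle^2,\qquad p\in T_xM,\tag{6.1}$$
*has nonnegative sectional curvature and an entire Grauert tube.*

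*Proof.* For $x\in M$ the vectors $x,P_0x,\dots,P_mx$ are orthonormal, so Lemma 6.1 applies with $\mathcal S'=\mathcal S$. For $p\perp\mathcal Sx$, formula (3.2) reduces to (6.1). The curvature is therefore nonnegative by Proposition 2.1(ii).

Let $X\subset\mathbb C^N$ be defined by the equations of $M$, with the inner product extended bilinearly. The same orthonormality shows that $X$ is a complex manifold of complex dimension $\dim M$. For $w=(x,p)$ with $p\in T_xM$, let $\gamma_w(z)$ be the first component of $e^{z\mu(w)}w$. This is an entire curve in $X$ which extends the geodesic with initial covector $w$. Define
$$\Phi:TM\cong T^*M\to X,\qquad\Phi(w)=\gamma_w(i).$$

A vector in the kernel of $d\Phi_w$ is a real vector in $d\pi(L_w(i))$. The form $q$ vanishes on real vectors, so this vector is zero by Proposition 2.1(i). Thus $\Phi$ is a local diffeomorphism, and we give $TM$ the complex structure pulled back from $X$.

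The geodesic with initial velocity $y\dot\gamma_w(t)$ is $s\mapsto\gamma_w(t+ys)$. Setting $s=i$ gives
$$\Phi(y\dot\gamma_w(t))=\gamma_w(t+iy),$$
which is holomorphic in $t+iy$. ∎

*Remark.* The metric (6.1) is a Cheeger deformation [C] of the induced metric along the action of $\mathrm{Spin}(m+1)$. Cheeger's argument does not give the theorem, since the induced metric in general has some negative curvature. For $m=1$, (6.1) is the normal homogeneous metric on $SO(l)/SO(l-2)$.

## §7. Applications

### Isoparametric hypersurfaces

We use the classification theorem, completed in [Mi] and [Chi]: a closed connected isoparametric hypersurface of a round sphere is either homogeneous or a tube about one of the manifolds $M$.

In the second case the other focal manifold $M_-$ is described in [FKM]. Let $S^m$ be the unit sphere in $\operatorname{span}(P_0,\dots,P_m)$, and let $\zeta\to S^m$ be the bundle of rank $l$ with fibre $\ker(P-I)$ at $P$. Then $M_-$ is the sphere bundle of $\zeta$, and $S^{N-1}\setminus M$ deformation retracts onto it.

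**Corollary 7.1.** *Every closed isoparametric hypersurface of a round sphere, and each of its focal manifolds, admits a metric with an entire Grauert tube. In particular, it admits nonnegative sectional curvature.*

*Proof.* Homogeneous spaces and
$$M_-\cong(\mathrm{Spin}(m+1)\times S^{l-1})/\mathrm{Spin}(m)$$
are covered by Aguilar's theorem, and $M$ by Theorem 6.2. The fields $P_jx$ trivialize the normal bundle of $M$ in the sphere. So a tube about $M$ is diffeomorphic to $M\times S^m$, and we take the product metric. ∎

### Vector bundles over spheres

Cheeger and Gromoll [CG] asked whether every vector bundle over a sphere carries a complete metric of nonnegative curvature. This is known for homogeneous bundles, for all bundles after stabilization [Ri], and over some spheres of low dimension [GZ]. We do not answer the general question, but we settle it for all Clifford bundles.

Write $x=x_++x_-$ according to the eigenspaces of $P_0$. The matrices $P_1,\dots,P_m$ interchange these eigenspaces. Put
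$$E=\{x:\ |x_+|=1,\ \langle P_jx_+,x_-\rangle=0\ \text{ for }1\le j\le m\}.$$
The map $x\mapsto x_+$ makes $E$ a Euclidean vector bundle of rank $l-m$ over $S^{l-1}$. Its unit sphere bundle is $\sqrt2\,M$.

**Theorem 7.2.** *$E$ carries a complete real analytic metric of nonnegative sectional curvature.*

*Proof.* Lemma 6.1, with $\mathcal S'=\operatorname{span}(I+P_0,P_1,\dots,P_m)$, gives a positive Hamiltonian $H_E$. Let $2H'$ be the squared length of the restriction of a covector to the fibre:
$$2H'=|p_-|^2-\sum_{j\ge1}\langle P_jx_+,p\rangle^2 .$$
In a local orthonormal trivialization, $H'$ generates free motion in the fibres. So its flow is complete. Its Lagrangians are the sums of the vertical space of the base and the spaces $\{(-ze,e)\}$, so $H'$ is positive.

The functions $|p_-|^2$ and $\langle P_jx_+,p\rangle$ are components of $\mu$, because $I-P_0\in\mathcal S$ and $P_j(I+P_0)\in\mathfrak l$. Hence $\{H_E,H'\}=0$. By Proposition 2.2, $H_E+H'$ is positive, and in particular has a complete flow. In view of Proposition 2.1, it remains to show that it is a positive definite quadratic form on each cotangent space.

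If $x\in E$ and $x_-\neq0$, a suitable rescaling of $x_+$ and $x_-$ carries $x$ into $M$. This rescaling is induced by an element of $G$. So $H_E\ge0$ at $x$ by (6.1), and by continuity $H_E\ge0$ everywhere.

Suppose that $H'=0$ at a nonzero covector. Subtracting normal vectors, we may represent the covector by $p\neq0$ with $p_-=0$ and $p\perp x_+$. Then (3.2) gives
$$2H_E=2|p|^2+\sum_{1\le j<k}\langle P_jP_kx_+,p\rangle^2>0.\qquad∎$$

### Biquotients

Fix a prime $r\ge7$ and let $m=2(r-1)$. Take the Clifford system which is the sum of $k$ copies of one irreducible system, with $k$ prime to $r$. For example, $r=7$ gives $m=12$, $l=64k$ and $\dim M=128k-14$. Put
$$d=\frac{l-m}2,\qquad d'=\frac l2=d+r-1 .$$
Both numbers are even, and $M$ is a bundle of $(2d-1)$-spheres over $S^{2d'-1}$. Cohomology will have coefficients in $\mathbb F_r$. The homotopy types of the manifolds $M$ were studied by Wang [Wa]. We need only the following fact.

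**Lemma 7.3.** *The Steenrod operation $\mathcal P^1:H^{2d-1}(M)\to H^{2d'-1}(M)$ is nonzero.*

*Proof.* By [ABS], $\zeta$ represents $k$ times a generator of $\widetilde{KO}(S^m)\cong\mathbb Z$. So $\operatorname{ch}_{r-1}(\zeta\otimes\mathbb C)$ is $k$ or $2k$ times an integral generator. The operation $\mathcal P^1$ multiplies the Thom class of $\zeta$ by
$$\tfrac12(r-1)!\operatorname{ch}_{r-1}(\zeta\otimes\mathbb C),$$
which is nonzero modulo $r$. By the exact sequence of the disc and sphere bundles, $\mathcal P^1:H^{l-1}(M_-)\to H^{l-1+m}(M_-)$ is nonzero. Finally, $M_-\simeq S^{2l-1}\setminus M$, and Spanier–Whitehead duality gives the assertion. ∎

A *biquotient* $\Gamma/\!\!/\Delta$ is the quotient of a compact Lie group $\Gamma$ by a free two-sided action of a compact group $\Delta$. The *degrees* of a compact group are the integers $j$ for which its $(2j-1)$-st rational homotopy group is nonzero. We write $h(\cdot)$ for the largest degree.

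We use the following consequence of Totaro's structure theorem [To-II, §3 and Theorem 4.8]. *A simply connected biquotient $B$ can be written as $\Gamma/\!\!/\Delta$, with $\Gamma$ simply connected and $\Delta$ connected, so that every simple factor $\Gamma_i$ of $\Gamma$ has a degree $j\ge h(\Gamma_i)/2$ with $\pi_{2j-1}(B)\otimes\mathbb Q\ne0$.*

**Theorem 7.4.** *For all sufficiently large $k$ prime to $r$, the manifold $M$ is not homotopy equivalent to a biquotient.*

*Proof.* Suppose that $M\simeq\Gamma/\!\!/\Delta$, written as above. Then $h(\Gamma_i)\le l$ for all $i$. Since $\pi_2(M)=0$, the group $\Delta$ is simply connected. So it acts through homomorphisms $\lambda,\rho:\Delta\to\Gamma$, with orbit map $\iota(\delta)=\lambda(\delta)\rho(\delta)^{-1}$.

As $r\ge7$, the cohomology rings of $\Gamma$ and $\Delta$ are exterior algebras. Denote their spaces of indecomposables by $Q(\cdot)$, and the part of dimension $2j-1$ by $Q_j(\cdot)$. On these spaces $\iota^*=\lambda^*-\rho^*$.

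The rational homotopy sequence gives $\operatorname{rank}\Gamma=\operatorname{rank}\Delta+2$. Comparing total dimensions, we see that the Serre spectral sequence of $\Delta\to\Gamma\to\Gamma/\!\!/\Delta$ collapses. Hence $\iota^*:Q(\Gamma)\to Q(\Delta)$ is onto, and its kernel has a basis $u\in Q_d(\Gamma)$, $u'\in Q_{d'}(\Gamma)$ coming from $M$. By Lemma 7.3, $\mathcal P^1u\ne0$. We shall produce a nonzero element of the kernel in $Q_{d+2}(\Gamma)$. Since $d<d+2<d'$, this is a contradiction.

Take $k$ so large that $d>30$. Then only classical simple groups $C$ have degrees $\geq d$. Let $y_j^C\in Q_j(C)$ be the suspension of the $j$-th Chern class of the standard complex representation. For even $j\ge d$ we have the following standard facts (see [MT]).

- The class $y^C_j$ is nonzero exactly when $j\le h(C)$, and $\mathcal P^1y^C_j$ is a multiple of $y^C_{j+r-1}$.
- The class $y^C_j$ spans $Q_j(C)$, unless $C=\mathrm{Spin}(2j)$. In that case there is one more generator, the Euler generator. It is pulled back from $S^{2j-1}$, so $\mathcal P^1$ annihilates it.

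Write
$$u=\sum_ic_i\,y_d^{\Gamma_i}+e,$$
where $e$ is a combination of Euler generators of factors $\mathrm{Spin}(2d)$. Since $\mathcal P^1u\neq0$, we have $c_i\neq0$ for some $i$ with $h(\Gamma_i)\ge d'$. Therefore
$$u''=\sum_ic_i\,y_{d+2}^{\Gamma_i}\ne0 .$$

Let $C$ be a simple factor of $\Delta$ with $h(C)\ge d+2$. The standard representation of $\Gamma_i$ has dimension at most $l+2$. An irreducible representation of $C$ which is not trivial, standard, or dual to the standard one has dimension at least a constant times $d^2$. For large $k$, then, only these three occur when the standard representation of $\Gamma_i$ is restricted to $C$ by $\lambda$ or $\rho$. Suspended Chern classes are additive, and those of even index are unchanged by duality. So there are integers $t_i$, independent of $j$, with
$$\iota^*y_j^{\Gamma_i}\big|_C=t_i\,y_j^C\qquad(j\text{ even}).$$

Next, a nontrivial real representation of $C$ of dimension $2d$ exists only if $C$ is a spin group. It is then the sum of one standard representation and a trivial one. So $\iota^*e|_C$ is zero, or a multiple of the Euler generator of $C$.

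The coefficient of $y_d^C$ in the equation $\iota^*u=0$ now gives $\sum c_it_i=0$. Hence $\iota^*u''|_C=0$. The remaining simple factors of $\Delta$ have $Q_{d+2}=0$. Thus $\iota^*u''=0$, the desired contradiction. ∎

*Remarks.* (1) A closed simply connected manifold produced by Aguilar's construction is a biquotient. Indeed, after passing to the universal cover of the product, the acting group is connected. It acts cocompactly, hence transitively, on the Euclidean factor, and one may pass to the stabilizer of the origin. So the manifolds of Theorem 7.4 have entire Grauert tubes but do not arise from that construction, even up to homotopy.

(2) For the same Clifford systems, $E$ is not a homogeneous vector bundle. More generally, it is not associated to any biquotient presentation of its base, since its sphere bundle would then be a biquotient.
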